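\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Pc}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\crn}{\operatorname{cr}}

\title{Quantum invariants distinguish exponentially few prime knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the prime knots with at most $n$ crossings as $n$ tends to infinity. We prove that the Jones polynomial, integral Khovanov homology, and even the collection of all Reshetikhin--Turaev invariants take exponentially fewer values than there are such knots. This confirms a conjecture of Tubbenhauer and Zhang. The same holds for every invariant that is preserved by one nontrivial move between locally unknotted tangles. Along the way, we show that the number of these knots has a limiting exponential growth rate, and that every locally unknotted tangle occurs with positive density in a random prime knot.
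\end{abstract}
\maketitle

\section{Introduction}

Auffinger, Lerario and Lundberg \cite{ALL}, building on work of Nazarov--Sodin \cite{NS} and Sarnak--Wigman \cite{SW}, proved a limit law for the homotopy types in a random geometric complex. Their argument has two parts. A global count is sandwiched between counts in windows of fixed size, with an error carried by the boundaries of the windows. Any prescribed topology can then be planted in a window at a bounded price, and so it occurs with positive density. Here we prove an analogue of this positive-density statement in knot theory, where the random object is a uniformly chosen prime knot with at most $n$ crossings.

Ernst and Sumners \cite{ES} showed that the number of such knots grows at least like $2^n$, and Welsh \cite{We} gave an exponential upper bound. More is known in the alternating case, where minimal diagrams are classified. Sundberg and Thistlethwaite \cite{ST} found the growth rate of prime alternating links, and Chapman proved pattern theorems for knot diagrams \cite{Ch1} and for alternating knots \cite{Ch2}. For arbitrary prime knots, Malyutin \cite{Ma} and Belousov--Malyutin \cite{BM} showed how to insert a single pattern, and deduced that the proportion of hyperbolic knots does not tend to one.

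A basic question about an invariant is how many knots it tells apart. On the evidence of the knot tables, Tubbenhauer and Zhang \cite{TZ} conjectured that for the Jones polynomial, Khovanov homology and several of their relatives, the number of values divided by the number of prime knots decays exponentially (see also \cite{OS}). Exponential decay was proved for alternating links in \cite{LTV}.

What is new here is that we treat all prime knots, for which no classification of minimal diagrams is available. We use diagrams only to bound crossing numbers from above.

\subsection{The detection problem}
Let $\Pc_n$ be the set of isotopy classes of unoriented prime knots $K$ with crossing number $\crn(K)\le n$, and let $P_n=\#\Pc_n$. Identifying mirror images would change our counts by a factor of at most two.

\begin{thm}\label{thm:main}
There is $c>0$ such that, for all large $n$,
\[ \#\{I(K):K\in\Pc_n\}\le e^{-cn}P_n \]
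whenever $I$ is one of the following:
\begin{enumerate}
\item[(a)] the collection of the Reshetikhin--Turaev invariants of all finite-dimensional representations of all complex simple Lie algebras;
\item[(b)] any invariant preserved by Conway mutation, such as the Alexander, Jones, HOMFLYPT and Kauffman polynomials;
\item[(c)] bigraded Khovanov homology with integer coefficients.
\end{enumerate}
\end{thm}

\begin{remark}
It follows that, with probability at least $1-e^{-cn/2}$, the value of $I$ on a uniformly random knot of $\Pc_n$ is shared by at least $e^{cn/2}$ knots of $\Pc_n$.
\end{remark}

\subsection{The local model (moves and patterns)}
A \emph{tangle} is a finite family of disjoint arcs, called strings, properly embedded in a ball. It is \emph{locally unknotted} if every smaller ball that meets it in a single arc meets it in an unknotted arc. A \emph{copy} of a tangle $Q$ in a knot is a ball meeting the knot in a tangle homeomorphic to $Q$.

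Two tangles $T_0,T_1$ in the same ball, joining the same pairs of endpoints, define a \emph{move}: replace an embedded copy of one by the other. Two knots are \emph{equivalent} if a sequence of such moves relates them.

\begin{thm}\label{thm:moves}
Suppose that $T_0$ and $T_1$ are locally unknotted and not isotopic relative to the boundary. There is $c>0$ such that, for all large $n$, the set $\Pc_n$ meets at most $e^{-cn}P_n$ equivalence classes.
\end{thm}

The proof needs many places where the move can be made cheaply. Fix a minimal diagram of each prime knot. A \emph{system} $\Gamma$ for a diagram $D\subset S^2$ is a finite family of disjoint circles, each of which meets $D$, transversally and away from the crossings. We write $|\Gamma|$ for the total number of intersection points. The circles cut $S^2$ into \emph{regions}, and the spheres over them cut $S^3$ correspondingly. A region \emph{contains} $Q$ if the part of $S^3$ over it contains a copy of $Q$. The copy need not be visible in $D$.

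\begin{prop}[Existence of all patterns]\label{prop:all}
Let $Q$ be a locally unknotted tangle. There are $c,\delta>0$ such that, for large $n$ and all but $e^{-cn}P_n$ knots of $\Pc_n$, the minimal diagram has a system $\Gamma$ with $|\Gamma|\le n$ and with at least $\delta n$ regions containing $Q$.
\end{prop}

Both results rest on the following limit law.

\begin{thm}\label{thm:limit}
The limit $\lambda=\lim_{n\to\infty}P_n^{1/n}$ exists, and $2\le\lambda<\infty$.
\end{thm}

\begin{remark}
The hypothesis of Proposition \ref{prop:all} is necessary, since a locally knotted tangle lies in at most one prime knot. Our constants $c$ are very small. All statements concern knots with \emph{at most} $n$ crossings, and we make no claim about exactly $n$ crossings.
\end{remark}

\noindent{\bf Outline of the paper.}
Section \ref{sec:prelim} gathers the tools, among them two facts about windows in a knot diagram. A prime knot is determined by the contents of its windows (Lemma \ref{lem:group}), and the windows can be read off from a slightly larger prime knot (Lemma \ref{lem:rigid} and Proposition \ref{prop:decode}). Theorem \ref{thm:limit} follows in Section \ref{sec:limit}. Section \ref{sec:semi} compares windows at two scales. Theorems \ref{thm:main} and \ref{thm:moves} are deduced from Proposition \ref{prop:all} in Section \ref{sec:global}, and that proposition is proved in Section \ref{sec:pos}. In the last two sections a binomial gain outweighs an exponential price, as in the pattern theorems of Kesten \cite{Ke} and Bender--Gao--Richmond \cite{BGR}.

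\smallskip
\noindent{\bf Historical Note.}
Telling the entries of a knot table apart has been a difficulty since the tables of Tait, Kirkman and Little. The tables now reach twenty crossings, where there are $1{,}847{,}319{,}428$ prime knots \cite{Th}. Mutant pairs first appear at eleven crossings. By Theorem \ref{thm:main}(b), they eventually become the rule.

\section{Preliminary material}\label{sec:prelim}

We work in the PL category. Homeomorphisms of $3$-manifolds preserve orientation, and $C$ denotes an absolute constant whose value may change.

\subsection{Tangles and graphs}
A \emph{two-point sphere} for a knot or spatial graph meets it transversally in two points, neither of them a vertex. A ball is \emph{trivial} if it meets the knot or graph in one unknotted arc. A sphere is \emph{incompressible} if it is so after the knot is removed. A two-string tangle is \emph{prime} if it is locally unknotted and has incompressible boundary.

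For a nontrivial oriented knot $J$, let $J^{(r)}$ consist of $r$ parallel zero-framed copies of an arc tied in $J$. For $r\ge2$ it is locally unknotted, because two neighboring strings can be closed up to an unknot. The tangle $J^{(2)}$ is prime, because a compressing disc would turn each string into a local knot. Put $\Theta=(\text{trefoil})^{(3)}$.

\begin{lemma}\label{lem:color}
Suppose that $K$ contains $r$ disjoint copies of $\Theta$. Then there are $2^r$ homomorphisms $\pi_1(S^3\setminus K)\to S_3$ that send meridians to transpositions and have image of order two on the complement of the copies. In particular $r\le4\crn(K)$.
\end{lemma}

\begin{proof}
Take a nonconstant Fox $3$-coloring of a trefoil arc. Passing under three strands of one color has the same effect as passing under one. Hence $\Theta$ has a nonconstant coloring in which all six ends agree. In each copy choose either this coloring or the constant one. If $r\ge1$, then $K$ is nontrivial, and coloring the edges of a minimal diagram gives $2^r\le3^{2\crn(K)}$.
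\end{proof}

The next argument is that of Lickorish \cite{Li}.

\begin{lemma}\label{lem:glue}
Let $B_1,\dots,B_k$, $k\ge2$, be disjoint balls meeting a knot $L$ in prime tangles, and let $W$ be the complement of their interiors. Assume that
\begin{equation}\label{eq:star}
\text{every two-point sphere in $W$ bounds a trivial ball in $W$.}
\end{equation}
Then each $\partial B_i$ is incompressible, $L$ is prime, and the complement of each $B_i$ is a prime tangle.
\end{lemma}

\begin{proof}
A compressing disc for $\partial B_1$ in $W$ cuts the complement of $B_1$ into two balls with one arc each. By \eqref{eq:star} both lie in $W$, which leaves no room for $B_2$. The spheres $\partial B_i$ do not compress inwards either, so an innermost circle argument shows that they are incompressible. In particular $L$ is nontrivial.

Isotope a two-point sphere $\Sigma$ to meet $\bigcup\partial B_i$ in as few circles as possible. By incompressibility, no circle bounds a disc in $\Sigma\setminus L$. An innermost circle therefore bounds a once-punctured disc in $\Sigma$ and, by parity, one in $\partial B_i$. These discs form a two-point sphere in $B_i$ or in $W$, which bounds a trivial ball there. Pushing across this ball would remove the circle. So $\Sigma$ lies in some $B_i$ or in $W$, and bounds a trivial ball.

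Finally, a local knot outside $B_i$ would place $\partial B_i$ in a trivial ball. The group of such a ball is cyclic, contrary to incompressibility.
\end{proof}

Our \emph{graphs} are connected four-valent graphs in $S^3$, given by diagrams with crossings and vertices. Each vertex has a standard small ball, in which the graph is a horizontal cross. A homeomorphism of $S^3$ carrying one graph to another is \emph{flat} at a vertex if it maps its ball to a vertex ball by a rotation about the vertical axis. It is an \emph{isomorphism} if it is flat at every vertex.

A graph is \emph{reduced} if it has at least three vertices and every two-point sphere bounds a trivial ball. We may \emph{fill} its vertex balls with prime tangles whose strings follow an Euler circuit. The result is a prime knot by Lemma \ref{lem:glue}.

\subsection{Regions and windows}
Let $\Gamma$ be a system for a diagram $D$ of $K$. Cap each $\gamma\in\Gamma$ with a disc on either side of $S^2$, obtaining disjoint spheres $S_\gamma$. For a region $R$, let $\hat R$ be the corresponding part of $S^3$, let $v(R)$ be the number of crossings in $R$, and let $b(R)=\#(D\cap\partial R)$.

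The \emph{type} of $R$ is the homeomorphism class of $(\hat R,K\cap\hat R,\partial R)$. It is determined by the \emph{picture} $(R,D\cap R)$. There are at most $C^e$ planar maps with $e$ edges \cite{Tu}. After adding edges to connect a picture, we can therefore specify it by $O(v(R)+b(R))$ bits.

\begin{lemma}\label{lem:windows}
Let $D$ have $n$ crossings, and let $8\le m\le M<n$. There are disjoint systems $\Gamma_m,\Gamma_M$ such that, for $r\in\{m,M\}$, we have $|\Gamma_r|\le Cn/\sqrt r$, and the regions of $\Gamma_r$ that contain crossings are disjoint and satisfy $r/8\le v\le r$. We call these regions \emph{$r$-windows}. Each $m$-window lies in the interior of an $M$-window.
\end{lemma}

\begin{proof}
We first split a connected plane graph $H$, with $N\ge8$ vertices and degrees at most four, into two connected parts with at least $N/8$ vertices each, by cutting $O(\sqrt N)$ edges. Loops may be ignored.

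If some component of some $H-x$ has between $N/8$ and $7N/8$ vertices, cut it off. Otherwise each $H-x$ has a component with more than $7N/8$ vertices. Following these components in the block tree, we reach a $2$-connected block $H_0$ such that each component of $H-E(H_0)$ has at most $N/8$ vertices. Use these sizes as weights on the vertices of $H_0$. Miller's theorem \cite{Mi} states that a $2$-connected plane graph with $O(N)$ vertices, faces of bounded length, and no face carrying more than $2/3$ of the weight has a simple cycle of length $O(\sqrt N)$ with at most $2/3$ of the weight on either side. Apply it to the dual of $H_0$, with each edge subdivided. A simple dual cycle cuts $H_0$ into two connected parts, as required.

Now split $D$ repeatedly until all parts have at most $M$ vertices, and continue until all have at most $m$. Splitting a part of size $N$ costs $O(N^{-1/2})$ edges per vertex, and the sizes decrease geometrically. Thus $O(n/\sqrt r)$ edges are cut down to scale $r$. The window of a part is a thin neighborhood of its induced subgraph, together with the complementary discs that miss $D$. Use thinner neighborhoods at scale $m$, and let $\Gamma_r$ consist of the boundary circles of the windows.
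\end{proof}

The following definition extends the insoluble crossings of \cite{BM}. Orient a prime knot $K$, and label each edge of $D$ by its Wirtinger generator in $\pi=\pi_1(S^3\setminus K)$.

\begin{defi}[Essential circles]
A disc bounded by a circle of $\Gamma$ is \emph{monochromatic} if all edges meeting it have the same label. Equivalently, the complement of $K$ in the ball over it has cyclic image in $\pi$. A circle is \emph{essential} if neither of its discs is monochromatic. The essential circles form the system $\Gamma^e$.
\end{defi}

Two monochromatic discs cannot cover $S^2$, since they would share an edge and $\pi$ would be cyclic. The maximal ones are therefore disjoint, and they contain exactly the inessential circles. Hence each region of $\Gamma^e$ consists of one region of $\Gamma$, called its \emph{core}, and some maximal monochromatic discs.

\begin{lemma}\label{lem:group}
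Remove from $S^3$ the balls over some disjoint monochromatic discs, leaving $Y$. The pair $(Y,K\cap Y)$, with its arcs oriented, determines the prime knot $K$ up to mirror image.
\end{lemma}

\begin{proof}
For each removed ball $\Delta$, the map $\pi_1(\Delta\setminus K)\to\pi$ factors through the linking number with $K$. The linking number is already surjective on $\pi_1(\partial\Delta\setminus K)$, and there it is determined by the orientations of the arcs. By van Kampen's theorem, $\pi$ is the quotient of $\pi_1(Y\setminus K)$ by the kernels of these maps $\pi_1(\partial\Delta\setminus K)\to\Z$. The group of a prime knot determines it up to mirror image \cite{Wh,GL}.
\end{proof}

\subsection{Frames}
Add to $D$ each circle $\gamma\in\Gamma$ and a close parallel copy on either side. Call these circles \emph{rings}, and declare their intersections with $D$ to be vertices. This gives a graph $G(D,\Gamma)$ with $3|\Gamma|$ vertices and no new crossings. The \emph{frame} of $\gamma$ consists of its three rings and the short arcs of $K$ between them.

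\begin{lemma}\label{lem:reduced}
For $\Gamma\neq\emptyset$, the graph $G(D,\Gamma)$ is reduced in each of two cases:
\begin{enumerate}
\item[(a)] $K$ is prime and all circles of $\Gamma$ are essential;
\item[(b)] $\Gamma$ consists of close parallel copies of one circle, which meets $D$ at least four times and has locally unknotted tangles on both sides.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph is an edge-disjoint union of closed curves, so a two-point sphere $\Sigma$ meets only one of them. If this is a ring, all other curves lie on one side of $\Sigma$. The other side is trivial because the ring is unknotted.

Suppose that $\Sigma$ meets $K$. For any ring $\rho$ we can isotope $\Sigma$ off $S_\rho$, keeping $K\cup\rho$ fixed. Indeed, a circle of $\Sigma\cap S_\rho$ that is innermost in a hemisphere has linking number zero with $K$. It thus bounds a disc in $\Sigma\setminus K$, and the two discs bound a ball missing the connected set $K\cup\rho$.

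In case (a), one side of $\Sigma$ is trivial for $K$. If it contained a ring $\rho$, then after the isotopy it would contain one side of $S_\rho$, and $\rho$ would be inessential. In case (b), neighboring rings are joined by at least four edges, so all rings lie on one side of $\Sigma$. After the isotopy the other side lies in a locally unknotted tangle.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let a homeomorphism $\varphi$ of $S^3$ carry $G(D,\Gamma)$ to $G(D',\Gamma')$, knot to knot and middle rings to middle rings. Suppose that it is flat at all vertices in the frames of a subfamily $\Gamma_0\subset\Gamma$. Then, without changing $\varphi$ on the graph, we may arrange that $\varphi(S_\gamma)=S_{\varphi(\gamma)}$ for all $\gamma\in\Gamma_0$.
\end{lemma}

\begin{proof}
The frame of $\gamma$ goes to the frame of $\varphi(\gamma)$. Its ribbon neighborhood in $S^2$ goes to a ribbon that differs from the planar one by $t_e$ full twists along each edge $\varphi(e)$. An edge $e$ of $\gamma$ is the intersection of two squares $a,a'$ of the frame. If $a'$ is pushed upwards off the ribbon, its linking number with $a$ is zero. The linking number of their images is $\pm t_e$. Hence $t_e=0$, and we may assume that $\varphi$ matches $S_\gamma$ with $S_{\varphi(\gamma)}$ near $\gamma$.

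What remains of the spheres are two families of disjoint discs, with the same boundaries, in the exterior of a connected graph. This exterior is irreducible, so the families are isotopic relative to the boundary.
\end{proof}

\subsection{Markers}
Draw the octahedral graph in $S^2$, with poles $0,\infty$ and equator $1,2,3,4$. It is reduced, since it is $4$-edge-connected and each edge lies on an unknotted triangle. Let $O$ be the complement of its vertex balls. With cone angle $\pi$ along the edges, $O$ is a hyperbolic orbifold: its interior is the double of the regular ideal octahedron.

\begin{defi}[Markers]
Fill the octahedral graph with prime tangles along the circuit
\[ \infty,1,0,3,\infty,2,3,4,1,2,0,4,\infty, \]
using $(\text{trefoil})^{(2)}$ at $0$ and a tangle containing $\Theta$ at $1$. The complement of the ball at $\infty$ is a \emph{marker}.
\end{defi}

A marker is prime by Lemma \ref{lem:glue}. Each of its strings visits $0$ once, and so is knotted by itself.

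\begin{lemma}\label{lem:exist}
Every locally unknotted tangle $Q$ is contained in a marker.
\end{lemma}

\begin{proof}
Draw $Q$ and $\Theta$ side by side in a disc. Their union is locally unknotted. Close it to a knot by arcs without crossings, repeatedly joining adjacent ends of different strings and then the last two ends. Frame the boundary of the disc and fill the vertices with prime tangles. By Lemmas \ref{lem:reduced}(b) and \ref{lem:glue}, the complement of one vertex ball is a prime tangle. Use it at the vertex $1$.
\end{proof}

Regard a prime knot or tangle as an irreducible orbifold with singular locus of order two. By Bonahon and Siebenmann \cite{BS}, it has a minimal family of disjoint incompressible tori and four-punctured spheres cutting it into Seifert fibered and atoroidal pieces, and this \emph{splitting} is unique up to isotopy. We use two standard consequences of uniqueness.
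\begin{enumerate}
\item[(S1)] Disjoint hyperbolic suborbifolds with incompressible toric boundary can be isotoped simultaneously onto pieces of the splitting, up to collars. (Split their complement and discard the superfluous surfaces.)
\item[(S2)] Inside a ball bounded by one of its spheres, the splitting is the splitting of that ball.
\end{enumerate}
Let $j(X)$ be the number of surfaces in the splitting of a marker $X$. For a set $\X$ of markers, an \emph{$\X$-ball} is a copy of a member of $\X$.

\begin{lemma}\label{lem:marker}
{\rm(a)} A self-homeomorphism of a marker that fixes the four endpoints is isotopic to the identity on the punctured boundary sphere.

{\rm(b)} Suppose that $j$ is constant on $\X$, and let $L$ be a prime knot. Any two maximal families of disjoint $\X$-balls, with at least three members each, are related by a homeomorphism of $(S^3,L)$.
\end{lemma}

\begin{proof}
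(a) The map may be assumed to preserve $O$, the piece adjacent to the boundary. By Mostow--Prasad rigidity, its action on the cusp lattice preserves a Euclidean structure, and so has finite order. The pure mapping class group of the four-punctured sphere acts faithfully as the level two subgroup of $\mathrm{PSL}_2(\Z)$, which is torsion-free.

(b) Let $B_1,\dots,B_k$ be such a family. By Lemma \ref{lem:color}, no part of an unknot contains a marker. Thus \eqref{eq:star} holds, and the spheres $\partial B_i$ are incompressible, as are the other boundary spheres of the copies of $O$. No two of the $\partial B_i$ are parallel, since the product between them would contain a third marker.

By (S1), we may assume that the $B_i$ belong to the set $\F$ of all $\X$-balls bounded by spheres of the splitting. By (S2) and the constancy of $j$, no member of $\F$ properly contains another. So two members either are disjoint or cover $S^3$. No member covers $S^3$ together with $B_1$, as it would contain $B_2$ and $B_3$. Hence all other members miss $B_1$, and therefore miss each other. By maximality, the given family is $\F$.
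\end{proof}

Fix a marker $X$ and three diagrams of it in the standard ball, one for each pairing of the endpoints. Let $q$ bound their numbers of crossings. For a reduced graph $G$, let $G[X]$ denote any filling by these three models. If $G$ has $k$ vertices and $n$ crossings, then $L=G[X]\in\Pc_{n+qk}$. Let $\nu(L)$ be the size of a maximal family of disjoint copies of $X$ that includes the vertex balls. It depends only on $L$, by Lemma \ref{lem:marker}, and $\nu(L)\le4\crn(L)$.

\begin{prop}\label{prop:decode}
A knot $L$ arises as $G[X]$ from at most $72^k\binom{\nu(L)}{k}$ isomorphism classes of reduced graphs with $k$ vertices.
\end{prop}

\begin{proof}
Fix a maximal family $\F$ in $L$ as above. For each $G$, Lemma \ref{lem:marker}(b) gives a homeomorphism from $G[X]$ to $L$ that takes the vertex balls to members of $\F$. Record these $k$ members. For each, record also the model used (three choices) and the images of its endpoints ($24$ choices).

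If $G$ and $G'$ have the same record, we obtain a homeomorphism $G[X]\to G'[X]$ whose restriction to each vertex ball is a self-homeomorphism of a model fixing the endpoints. By Lemma \ref{lem:marker}(a), we may take it to be the identity on the vertex spheres. Extending by the identity gives an isomorphism $G\to G'$.
\end{proof}

\begin{lemma}\label{lem:extra}
Let $G=G(D,\Gamma)$ be reduced. Disjoint copies of $X$ in $G[X]$ that miss the vertex balls also miss the rings. They can be moved off all the spheres $S_\gamma$ by an isotopy fixing $G$.
\end{lemma}

\begin{proof}
A ring is an unknot. It cannot contain just one string of a copy, which is knotted, and it cannot contain both, by Lemma \ref{lem:color}. The boundaries of the copies therefore meet the hemispheres of the $S_\gamma$ in circles, which bound discs there that miss $G$ and the vertex balls. These boundaries are incompressible, as in the proof of Lemma \ref{lem:marker}(b). Since $G$ is connected, we can remove the circles, innermost first, by pushing across balls that miss $G$ and the vertex balls.
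\end{proof}

\section{Limit law for the number of prime knots}\label{sec:limit}

In this section we prove Theorem \ref{thm:limit}. By \cite{ES,We}, $2^n/C\le P_n\le C^n$ for large $n$, so only the existence of the limit is at issue.

Let $n$ be large and $r=\lfloor n^{2/3}\rfloor$. If $r<\crn(K)\le n$, then Lemma \ref{lem:windows} gives a system with $|\Gamma_r|\le Cn^{2/3}$. If no circle is essential, Lemma \ref{lem:group} determines $K$ up to mirror image from a single core, and hence from $O(n^{2/3})$ bits. So at least $P_n/2$ knots of $\Pc_n$ have an essential circle meeting the diagram at most $Cn^{2/3}$ times. Framing this circle gives a reduced graph $G_K$.

Take any sequence $K_1,\dots,K_N$ of these knots. Draw the graphs $G_{K_i}$ in a row, each with a square of its frame as the outer face. Choose disjoint arcs joining a vertex of $G_{K_i}$ to a vertex of $G_{K_{i+1}}$. Surround each arc closely by two parallel circles, and add these circles, with their intersections as new vertices. The resulting graph $G$ has at most $Nn$ crossings and at most $N\kappa$ vertices, where $\kappa=\lceil Cn^{2/3}\rceil$.

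The graph $G$ is reduced. By parity, a two-point sphere meets only one new circle or only one $G_{K_i}$. In the first case the rest of the graph is connected and contains all vertices, and the opposite side of the sphere is trivial. In the second case the sphere bounds a ball that is trivial for $G_{K_i}$. The adjacent new circles each meet at least two edges of $G_{K_i}$, so they lie outside this ball. By connectedness, so does everything attached to them.

Label each edge of $G$ according to whether it lies on $K_1$, on another $K_i$, on a ring or on a new circle. The labelled graph determines the sequence. Fix a marker $X$ and put $n'=n+q\kappa$, so that $G[X]\in\Pc_{Nn'}$. Proposition \ref{prop:decode} gives
\[ (P_n/2)^N\le P_{Nn'}\sum_{k\le N\kappa}C^k\binom{4Nn'}{k}\le P_{Nn'}\left(\frac{Cn'}{\kappa}\right)^{N\kappa}. \]
Let $N\to\infty$. Since $P_\ell$ is nondecreasing in $\ell$,
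\[ \liminf_{\ell\to\infty}\frac{\log P_\ell}{\ell}\ge\frac{\log P_n-O(n^{2/3}\log n)}{n+O(n^{2/3})}. \]
Taking the upper limit as $n\to\infty$ completes the proof. \qed

\section{Semi-local counts}\label{sec:semi}

Planting a pattern at two places of a diagram may give the same knot. In this section we find many places that can be told apart. Let $m$ be a large integer, and set
\[ \beta=m^{2/3},\qquad M=\lceil\exp(m^{5/6})\rceil. \]
For a prime knot $K$ with $\crn(K)>M$, fix systems $\Gamma_m,\Gamma_M$ in its minimal diagram as in Lemma \ref{lem:windows}.

Call the regions of $\Gamma_M^e$ \emph{blocks}, and those of $(\Gamma_m\cup\Gamma_M)^e$ \emph{cells}. A \emph{site} is a cell whose core is an $m$-window with $b\le\beta$. Two sites belong to the same \emph{class} if they lie in the same block and have the same type. Let $s(K)$ be the number of classes, with $s(K)=0$ if $\crn(K)\le M$.

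The core of a cell lies in no monochromatic disc, so it lies in the core of its block. Consequently a block contains at most $M$ sites.

\begin{prop}\label{prop:sites}
There is an absolute constant $\eta>0$ with the following property. If $m$ is large enough and $n\ge n_0(m)$, then at most $2^{n/2}$ knots $K\in\Pc_n$ have $s(K)<\eta n/m$.
\end{prop}

\begin{proof}
We may ignore the finitely many knots with $\crn(K)\le M$. We give a short description of each of the others. Put $\ell=|\Gamma_m|+|\Gamma_M|\le Cn/\sqrt m$. Fix an integer $t$, and call a class \emph{frequent} if it has at least $t$ members.

Keep the sites of frequent classes whole, and replace every other cell by its core. The parts of $S^3$ over these regions fit together to form a pair $(Y,K\cap Y)$ as in Lemma \ref{lem:group}. This pair is determined by the following data.
\begin{enumerate}
\item \emph{The pictures of the cores that were used.} At most $\ell/\beta$ of the $m$-windows have $b>\beta$, and at most $t\,s(K)$ sites lie in infrequent classes. The remaining cores have no crossings. This takes $O(\ell+m\ell/\beta+mt\,s(K))$ bits.
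\item \emph{For each frequent class, the picture of a member with the fewest crossings.} These members have at most $n/t$ crossings in total. This takes $O(\ell+n/t)$ bits.
\item \emph{For each site of a frequent class, the number of its class within its block.} There are at most $8n/m$ sites, so this takes $O((n/m)\log M)$ bits.
\item \emph{The gluings and orientations.} The cells form a tree, which we traverse depth first. For each cell we say whether it is described by (1) or by (3). In its model picture we indicate the circle leading to the parent, the circles left unglued, the circles of $\Gamma_M$, and the direction of $K$ at each boundary point. A gluing of two spheres with $b$ punctures that matches their equators has at most $2b$ possible isotopy classes. This takes $O(\ell)$ bits.
\end{enumerate}
If $s(K)<\eta n/m$, the total is at most
\[ Cn\left(m^{-1/6}+t\eta+1/t\right) \]
bits. Choose $t$ large, then $\eta$ small, then $m$ large, so that this is at most $n/4$. By Lemma \ref{lem:group}, each description belongs to at most two knots.
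\end{proof}

\section{The global count: proofs of Theorems \ref{thm:main} and \ref{thm:moves}}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:moves}}
In each case we exhibit a move that preserves $I$.

For (a) and (b) we reverse a companion, an idea found in Kuperberg \cite{Ku}. Let $J$ be a knot different from its reverse $J'$ \cite{Tr}, and take $T_0=J^{(2)}$ and $T_1=(J')^{(2)}$. Deleting one string shows that they are not isotopic relative to the boundary. They differ by a half-turn, so the move is a Conway mutation. This proves (b).

Color the knot by a representation $V$. By the cabling property \cite{RT}, the operator of $J^{(2)}$ is that of a single arc tied in $J$ and colored by $V_1\otimes V_2$, where each $V_i$ is $V$ or $V^*$. On an irreducible summand it is a scalar, namely the normalized invariant of $J$ in that color. These invariants do not detect the orientation of a knot (see \cite{Ku}). Hence $T_0$ and $T_1$ have the same operator, which proves (a).

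For (c), let $T_0$ be the pretzel tangle with a column of three crossings on the left and a column of two on the right, of the same handedness. Let $T_1$ have the columns interchanged. Both join the two left ends and the two right ends. They are locally unknotted because the pretzel knot $(3,2,-1)$ is trivial. They are not isotopic because the left string is knotted only in $T_0$.

The move preserves the numbers of positive and negative crossings. It therefore suffices to compare Bar-Natan's complexes \cite{BN} in the dotted cobordism category over $\Z$. Special mutations are also studied in \cite{KWZ,LTV}; we give the calculation for this one.

Let $E$ be the vertical smoothing, with dots $l,r$ on its left and right arcs. Let $H$ be the horizontal smoothing, and let $x$ and $y$ be the difference and the sum of its two dots. The saddle $s$ satisfies $sx=xs=0$, with $s^2=y$ on $H$ and $s^2=l+r$ on $E$. For a suitable handedness, the columns have the standard reduced complexes
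\[ E\xrightarrow{s}H\xrightarrow{x}H\xrightarrow{y}H,\qquad E\xrightarrow{s}H\xrightarrow{x}H. \]
After delooping the first term, their product for $T_0$ is
\[ E^2\to E^2\to E\oplus H\oplus E\to E\oplus H^2\to H^2\to H, \]
with differentials $d^0,\dots,d^4$ equal to
\[
\begin{pmatrix}1&l\\1&r\end{pmatrix},\quad
\begin{pmatrix}0&0\\-s&s\\0&0\end{pmatrix},\quad
\begin{pmatrix}2l&0&0\\s&x&0\\0&-x&s\end{pmatrix},\quad
\begin{pmatrix}-s&y&0\\0&x&x\end{pmatrix},\quad
\begin{pmatrix}-x&y\end{pmatrix}.
\]
The complex for $T_1$ is obtained by exchanging $l$ and $r$. In $d^0$ the exchange is undone by the automorphism $\left(\begin{smallmatrix}1&l+r\\0&-1\end{smallmatrix}\right)$ of the source. In degrees two and three, pass from coordinates $(a_i)$ and $(b_i)$ to $(a_1,a_2,a_1+a_3)$ and $(b_1-sb_2,b_2,b_2+b_3)$. This leaves $d^1$ unchanged and gives
\[ d^2=\begin{pmatrix}l-r&0&0\\s&x&0\\0&0&s\end{pmatrix},\qquad d^3=\begin{pmatrix}-s&0&0\\0&0&x\end{pmatrix}. \]
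The exchange now changes one sign. It is undone by negating the third coordinate in degree two, the first and third in degree three, and everything in degrees four and five. All these isomorphisms preserve the quantum grading. This proves (c). \qed

\subsection{Proof of Theorem \ref{thm:moves}}
We first enclose the move in a pair of markers.

\begin{lemma}\label{lem:pair}
There are markers $X_0,X_1$ in the same ball, differing by two moves, such that $j(X_0)=j(X_1)$ and no homeomorphism $X_0\to X_1$ fixes the four endpoints.
\end{lemma}

\begin{proof}
The hypotheses force $T_0$ and $T_1$ to have at least two strings. Draw them in a disc with boundary $\gamma$, and close them to knots $K_0,K_1$ by the same arcs without crossings. Frame $\gamma$ and a parallel circle $\gamma'$. The resulting graphs $G_0,G_1$ are reduced by Lemma \ref{lem:reduced}(b).

Take a marker $Z$ containing more than $4\max_i\crn(K_i)$ disjoint copies of $\Theta$, and fill both graphs with $Z$ in the same way. Let $Y_i$ be the complement of one fixed vertex ball in the frame of $\gamma'$. The $Y_i$ are prime tangles differing by one move.

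Suppose that a homeomorphism $h:Y_0\to Y_1$ fixes the endpoints. By (S1), the vertex spheres inside $Y_i$ belong to its splitting. No other sphere of the splitting bounds a copy of $Z$. Indeed, by (S2) that copy would miss the vertex balls, so by Lemma \ref{lem:extra} it would be a copy of $Z$ in $K_i$, contrary to Lemma \ref{lem:color}. We may thus assume that $h$ takes vertex balls to vertex balls.

Since $h$ preserves the order of points along each string, it fixes every endpoint of every vertex ball. By Lemma \ref{lem:marker}(a), we may redefine it to be the identity on these balls. Coning over the removed ball gives a homeomorphism $(S^3,G_0)\to(S^3,G_1)$ that matches corresponding edges and is flat on the frame of $\gamma$. By Lemma \ref{lem:rigid}, it may be taken to preserve $S_\gamma$. It preserves the equator and fixes the punctures, so it is isotopic to the identity on this punctured sphere. Then $T_0$ and $T_1$ are isotopic relative to the boundary, a contradiction.

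Let $X_0$ have $Y_0,Y_1$ at the vertices $1,2$ of the octahedron, and let $X_1$ have $Y_1,Y_0$ there. Use the same attaching maps, and the same tangles at the other vertices. Then $j(X_0)=j(X_1)$ by (S1) and (S2). A homeomorphism $X_0\to X_1$ fixing the endpoints may be assumed to preserve $O$. By the order along the strings, it would take $Y_0$ to $Y_1$ fixing the endpoints, which we have excluded.
\end{proof}

Choose one knot of $\Pc_n$ from each equivalence class that meets $\Pc_n$. Apply Proposition \ref{prop:all} with $Q=X_0$, and let $\mathcal A$ be the set of chosen knots that are not exceptional. It suffices to show that $\#\mathcal A/P_n$ is exponentially small.

Let $K\in\mathcal A$. The sum of $v+b$ over the regions of its system is at most $3n$. So we can select $r=\lfloor\delta n/2\rfloor$ regions that contain $X_0$ and have $v+b\le6/\delta$. Only finitely many pictures occur. For each picture, fix a copy of $X_0$ in $\hat R$ and a diagram in $R$ of the result of replacing it by $X_1$. Such a diagram exists by general position, since $\hat R$ is the union of $R\times[-1,1]$ and neighborhoods of two trees. Let $a$ bound the numbers of crossings in these diagrams. It does not depend on $n$.

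Put $u=\lfloor r/(e\lambda^a)\rfloor$. For each set $U$ of $u$ selected regions, let $K_U$ be obtained by making the replacement in the regions of $U$. This knot is equivalent to $K$ and has at most $n+au$ crossings. It is prime by Lemma \ref{lem:glue}, since \eqref{eq:star} holds for the $r$ copies in $K$ and depends only on their complement.

We claim that each knot type arises from at most $32n$ sets $U$. Extend the $r$ copies to a maximal family $\F$ of disjoint $\{X_0,X_1\}$-balls in $K$. It has at most $4n$ members, and it is also maximal in every $K_U$. The spheres of $\F$ meet all the $K_U$ in the same points, at most $16n$ in number, and in the same cyclic order.

Fix $U_0$. By Lemma \ref{lem:marker}(b), each $U$ with $K_U\cong K_{U_0}$ gives a homeomorphism preserving $\F$, and hence a rotation or reflection of this cyclic sequence. If $U$ and $U'$ give the same one, then some homeomorphism $K_U\to K_{U'}$ fixes all the points. Lemma \ref{lem:pair} forces $U=U'$, which proves the claim.

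Different members of $\mathcal A$ produce inequivalent knots. Therefore
\[ \#\mathcal A\cdot\binom ru\le32n\,P_{n+au}=\lambda^{n+au+o(n)}, \]
by Theorem \ref{thm:limit}. Since $\binom ru\ge(r/u)^u\ge(e\lambda^a)^u$, we obtain $\#\mathcal A\le e^{-u+o(n)}P_n$. As $u$ grows linearly in $n$, the theorem follows. \qed

\section{Positivity of all densities}\label{sec:pos}

It remains to prove Proposition \ref{prop:all}. Fix a marker $X$ containing $Q$, with its constant $q$. We keep the notation of Section \ref{sec:semi}.

\subsection{Planting markers}
Let $A\ge1$ be a constant depending only on $X$, to be specified below. Set
\[ s=\lfloor\eta n/m\rfloor,\qquad u=\lfloor s/(eA^\beta)\rfloor. \]
Since $\sqrt M$ grows faster with $m$ than $mA^\beta$, we can fix $m$ so large that Proposition \ref{prop:sites} applies and $|\Gamma_M|\le u$ for large $n$. Then fix $\delta>0$ so that $4M\delta n\le u$ for large $n$.

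Let $\mathcal B$ be the set of $K\in\Pc_n$ such that $s(K)\ge s$ and fewer than $\delta n$ blocks contain $Q$. We show that $\#\mathcal B/P_n$ is exponentially small. In view of Proposition \ref{prop:sites}, this proves Proposition \ref{prop:all} with $\Gamma=\Gamma_M^e$.

For $K\in\mathcal B$, choose $s$ sites from different classes. For each set $U$ of $u$ chosen sites, let $\Gamma_U$ consist of $\Gamma_M^e$ and the boundary circles of the sites in $U$. All these circles are essential, and $|\Gamma_U|\le2\beta u$. By Lemma \ref{lem:reduced}(a), the graph $G(D,\Gamma_U)$ is reduced. It has at most $6\beta u$ vertices, so
\[ L(K,U):=G(D,\Gamma_U)[X]\in\Pc_{n+6q\beta u}. \]

\begin{lemma}\label{lem:few}
We have $\nu(L(K,U))\le9\beta u$.
\end{lemma}

\begin{proof}
Extend the vertex balls to a maximal family. By Lemma \ref{lem:extra}, we may assume that the additional balls are copies of $X$ in $K$, each lying over one block. Fewer than $\delta n$ blocks are involved.

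Suppose that a block with core $R$ carries $r$ of them. Lemma \ref{lem:color} gives $2^r$ colorings of $D$ by transpositions that are constant on each complementary disc of the block. They are also constant on each monochromatic disc. Hence they are determined by their values on the at most $2v(R)+b(R)/2$ edges meeting $R$, and so $r\le4v(R)+b(R)$. Summing over the blocks involved, the number of additional balls is at most $4M\delta n+2|\Gamma_M|\le3u$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:all}}
We bound the number of pairs $(K,U)$ that give the same knot. Label the edges of $G(D,\Gamma_U)$ so as to record which lie on $K$, which of those lie in sites of $U$, which lie on middle rings, and which of those lie on $\Gamma_M^e$. For large $n$ we have $s>M$, so there are at least two blocks and $\Gamma_M^e\ne\emptyset$. Mark also one point of $K\cap\Gamma_M^e$ and a direction of $K$ there, independently of $U$.

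These data determine $(K,U)$. Indeed, suppose that $(K,U)$ and $(K',U')$ give isomorphic labelled graphs. Then $K=K'$, so the diagrams and the chosen sites agree. By Lemma \ref{lem:rigid}, the isomorphism may be taken to carry the spheres of $\Gamma_U$ to those of $\Gamma_{U'}$. It preserves $K\cap\Gamma_M^e$, one of its points, and the direction of $K$. It therefore preserves every arc of $K\setminus\Gamma_M^e$, and hence every block. Thus it carries each site of $U$ to a site of $U'$ in the same class. The chosen sites lie in different classes, so $U=U'$.

By Proposition \ref{prop:decode} and Lemma \ref{lem:few}, each knot $L(K,U)$ arises from at most $73^{9\beta u}$ isomorphism classes of graphs. A graph with at most $6\beta u$ vertices has at most $C^{\beta u}$ labellings and markings. Hence, with an absolute constant $C_0$,
\[ \#\mathcal B\cdot\binom su\le C_0^{\beta u}P_{n+6q\beta u}=(C_0\lambda^{6q})^{\beta u}\lambda^{n+o(n)}. \]
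Take $A=C_0\lambda^{6q}$, which does not depend on $m$. Since $\binom su\ge(eA^\beta)^u$, we conclude that $\#\mathcal B\le e^{-u+o(n)}P_n$. As $u$ grows linearly in $n$, the proof is complete. \qed

\end{document}
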